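\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumerate}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cond}[Th]{Condition}
\newtheorem{Quest}{Question}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Remark}[Th]{Remark}
\newtheorem{Example}[Th]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\dv}{\operatorname{div}}

\title{Rationally connected varieties farthest from Fano type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A rationally connected variety is birational to a tower of Fano type fibrations, and Krylov showed that one step is not always enough. We find the exact number of steps needed in dimension $n\geqslant 3$. It is $n-1$, and it is attained by varieties which are unirational and stably birational to varieties of Fano type. If the fibers are only required to be birational to varieties of Fano type, the exact number is $\lfloor (2n+1)/3\rfloor$.
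\end{abstract}

\section{Introduction}

A normal projective variety $Y$ is of \emph{Fano type} if $-(K_Y+\Delta)$ is ample for some klt pair $(Y,\Delta)$. Such varieties are rationally connected, and Cascini and Gongyo asked whether the converse holds up to birational equivalence \cite[Question~5.2]{CG}. Krylov gave counterexamples in every dimension $\geqslant 3$ \cite[Theorem~1.2]{Kr}. Koll\'ar then studied the stronger property of not being birational to a numerical Calabi--Yau pair, for conic bundles over $\PP^2$ \cite{Ko17}.

All these examples are Fano fibrations over a projective space, so they are built from Fano varieties in two steps. By the minimal model program (MMP), any rationally connected variety is built from Fano varieties in finitely many steps. To count the steps we use the following terms.

A \emph{fibration} of $X$ is a dominant rational map $X\dashrightarrow T$ with irreducible general fiber of positive dimension. We identify it with the subfield $\CC(T)\subset\CC(X)$. A \emph{model} of it is a morphism of normal projective varieties inducing the same field extension. We say that the fibration is
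\begin{itemize}
\item \emph{of Fano type} if the geometric generic fiber of some model is of Fano type;
\item \emph{weakly of Fano type} if its geometric generic fiber is birational to a variety of Fano type.
\end{itemize}
The \emph{length} $\ell(X)$ is the least $k$ for which there is a tower
\[
X=X_k\dashrightarrow X_{k-1}\dashrightarrow\dots\dashrightarrow X_0=\operatorname{Spec}\CC
\]
of fibrations of Fano type. The \emph{weak length} $\bar\ell(X)$ is defined in the same way with fibrations weakly of Fano type. Each of them equals $1$ exactly when $X$ is birational to a variety of Fano type. For Krylov's varieties both equal $2$.

\begin{Quest}
How large can $\ell(X)$ and $\bar\ell(X)$ be for a rationally connected variety $X$ of dimension $n$?
\end{Quest}

We answer this completely. The tool is a version of Krylov's theorem over an arbitrary base. Numerically Calabi--Yau fibrations, which include all fibrations of Fano type, are introduced in Definition~\ref{DefCY}.

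\begin{Th}\label{TechTh}
Let $S$ be a smooth projective variety, and let $X\to S$ be a fibration whose generic fiber is one of the following.
\begin{enumerate}[(i)]
\item The conic
\[
s(x^2-az^2)=(s-t)(y^2-bz^2),
\]
where $\dim S\geqslant2$, and $a,b,s\in\CC(S)$ and $t\in\CC$ satisfy Condition~\ref{CondConic}.
\item The del Pezzo surface of degree $1$
\[
sw^2=z^3+x^4z+s^2y^6
\]
in $\PP(1,1,2,3)$, where $\dim S\geqslant1$ and $s\in\CC(S)$ satisfies Condition~\ref{CondDP}.
\end{enumerate}
Let $X\dashrightarrow T$ be a fibration. If its general fiber is uniruled, then $\CC(T)\subset\CC(S)$. If it is numerically Calabi--Yau, then $\CC(T)\supset\CC(S)$. In particular, $X\to S$ is the only fibration of $X$ of Fano type.
\end{Th}

The two conditions can be met on every $S$ of the stated dimension, so the constructions can be iterated.

\begin{Th}\label{MainTh}
Every rationally connected variety $X$ of dimension $n\geqslant3$ satisfies
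\[
\ell(X)\leqslant n-1\qquad\text{and}\qquad\bar\ell(X)\leqslant\Big\lfloor\frac{2n+1}{3}\Big\rfloor,
\]
and both bounds are attained for every $n$. More precisely:
\begin{enumerate}[(i)]
\item For each $1\leqslant k\leqslant n-1$ there is a smooth projective unirational $n$-fold $X$ with $\ell(X)=k$, such that $X\times\PP^{4k-4}$ is birational to a variety of Fano type.
\item There is a smooth projective rationally connected $n$-fold $X$ with $\bar\ell(X)=\lfloor(2n+1)/3\rfloor$.
\end{enumerate}
\end{Th}

Part (i) also shows that being birational to a variety of Fano type is not a stable birational invariant.

As in \cite{Kr}, we pass to Mori fiber spaces and use a Noether--Fano inequality. Rigidity over bases of higher dimension goes back to Sarkisov \cite{Sa} for conic bundles, and was developed by Pukhlikov \cite{Pu} for other fibers. Rigidity alone does not exclude models of Fano type. For that we have to control the effective divisors on every Mori model (Condition~\ref{CondMain}).

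For conic bundles we use Koll\'ar's observation that, by adjunction, only double sections matter. The pencil of conics through four conjugate points, on which our equation is based, also appears in \cite{Ko17}. The base of a Mori model may be any birational model of $S$, so we need more than a bound for the degree of the branch divisor on $S$. We prove by a degeneration argument that all double sections are of general type (Lemma~\ref{LemDouble}). The closest earlier result is that of Diller, Ji and Riedl \cite{DJR}. By a different method, they exclude rational double sections of standard conic bundles over $\PP^2$ with very general discriminant of degree at least $18$.

For del Pezzo fibrations we use log canonical thresholds of the fiber, following \cite{Pa,Pu,Kr}, together with an automorphism of order $6$ having isolated fixed points.

\section{Preliminaries}

Varieties are normal, projective and complex unless the context indicates otherwise. A geometric generic fiber is defined over a field isomorphic to $\CC$, so all results apply to it as well. The total space of a Mori fiber space is terminal and $\QQ$-factorial. A divisor is \emph{$\QQ$-effective} if it is $\QQ$-linearly equivalent to an effective one.

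We use \cite[Corollaries~1.3.3 and~1.4.2]{BCHM} in the following form. For a $\QQ$-factorial klt pair, the relative MMP with scaling terminates if the boundary is relatively big. It ends with a Mori fiber space if the log canonical divisor is not relatively pseudo-effective.

\begin{Remark}\label{RemCan}
Let $\Theta\geqslant0$ be a $\QQ$-divisor on a smooth variety $S$. The pair $(S,\Theta)$ is canonical where $\mult\Theta\leqslant1$ and terminal where $\mult\Theta<1$; see \cite[\S3]{Ko97}. Suppose that $\mult\Theta\leqslant 1$ everywhere, and let $\Theta'$ be the proper transform on any birational model $S'$. Then sections of $m(K_S+\Theta)$ give sections of $m(K_{S'}+\Theta')$ for divisible $m$. In particular, $K_{S'}+\Theta'$ is big if $K_S+\Theta$ is ample.
\end{Remark}

\begin{Def}[{cf.~\cite{Ko17}}]\label{DefCY}
A fibration is \emph{numerically Calabi--Yau} if it has a model $Y\to T$ with the following property. For an ample divisor $H$ on $Y$ and every rational $\varepsilon>0$, the divisor $-K_Y+\varepsilon H$ is $\QQ$-effective on the generic fiber. We assume nothing about the singularities of the normal variety $Y$.
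\end{Def}

For the rest of this section, $X\to S$ is a morphism of smooth varieties and $\KK=\CC(S)$. The generic fiber $X_\eta$ is either a smooth conic, or a del Pezzo surface of degree $1$ and Picard rank $1$ over $\KK$. In both cases, every birational map over $\KK$ from $X_\eta$ to a Mori fiber space is an isomorphism. For surfaces this is the theorem of Manin and Iskovskikh; see \cite{Is}.

A \emph{Mori model} is a Mori fiber space $\pi:V\to S'$ with $\CC(V)=\CC(X)$ and $\CC(S')=\KK$. Its generic fiber is $X_\eta$, and $S'$ is $\QQ$-factorial. Since $\rho(V/S')=1$, each vertical prime divisor is a rational multiple of the pullback of a prime divisor on $S'$. For each horizontal prime divisor $\Phi$ we write
\[
\Phi\sim_\QQ m\,(-K_V+\pi^*G_\Phi),\qquad m>0.
\]
This defines a $\QQ$-divisor class $G_\Phi$ on $S'$.

\begin{Cond}\label{CondMain}
There is a $\QQ$-divisor $\Theta\geqslant0$ on $S$, of multiplicity at most $1$ everywhere, such that $L=K_S+\Theta$ is ample and on every Mori model:
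\begin{enumerate}[(i)]
\item $G_\Phi$ is big for every horizontal prime divisor $\Phi$;
\item $\frac12(G_\Phi+G_{\Phi'})-(K_{S'}+\Theta')$ is $\QQ$-effective for any two distinct horizontal prime divisors $\Phi$ and $\Phi'$.
\end{enumerate}
\end{Cond}

Let $W\to X$ be a birational morphism from a smooth variety, and let $h:W\to S$ be the induced map. For a $\QQ$-divisor $M$ on $W$, define $\deg M$ by requiring that the pushforward of $M$ to $X_\eta$ be numerically equivalent to $-(\deg M)K_{X_\eta}$.

\begin{Prop}[Noether--Fano inequality]\label{NF}
Assume Condition~\ref{CondMain}. If $M$ is nef and $\deg M\geqslant1$, then $K_W+M-h^*L$ is pseudo-effective.
\end{Prop}

\begin{proof}
By taking a limit, we may assume that $M$ is ample. Run the $K_W$-MMP over $S$ with scaling of $M$. By the rigidity of $X_\eta$, it ends with a Mori model $\pi:V\to S'$, where $S'\to S$ is a birational morphism. Put $\mu=1/\deg M\leqslant1$. Then $K_V+\mu M_V\sim_\QQ\pi^*G$ for some $G$, and $K_W+\mu M$ is non-positive on each step.

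The transforms $\Phi,\Phi'$ of two general members of a very ample multiple of $M$ satisfy $G_\Phi=G_{\Phi'}=G$. By Condition~\ref{CondMain}(ii) and Remark~\ref{RemCan}, the difference between $G$ and the pullback of $L$ is $\QQ$-effective. Hence $K_W+\mu M-h^*L$ is $\QQ$-effective.
\end{proof}

\begin{Prop}\label{PropUnique}
Assume Condition~\ref{CondMain}, and let $X\dashrightarrow T$ be a fibration.
\begin{enumerate}[(i)]
\item Every Mori fiber space birational to $X$ is a Mori model.
\item If the general fiber of $X\dashrightarrow T$ is uniruled, then $\CC(T)\subset\KK$.
\item If $X\dashrightarrow T$ is numerically Calabi--Yau, then $\CC(T)\supset\KK$.
\end{enumerate}
\end{Prop}

\begin{proof}
By a \emph{test curve} for a model $Y\to T$ we mean a general complete intersection curve $Z$ in a general fiber. Let $W$ be a common resolution of $X$ and $Y$. The curve $Z$ lies in the locus over which $W\to Y$ is an isomorphism, so we may view it on $W$. Test curves cover a dense subset of $W$, so they have non-negative degree on pseudo-effective divisors. They also connect general pairs of points of a general fiber. As $L$ is ample, we get
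\begin{equation}\label{EqTest}
h^*L\cdot Z\leqslant0\quad\Longrightarrow\quad\KK\subset\CC(T).
\end{equation}

(i) Let $\pi:V\to S'$ be a Mori fiber space birational to $X$, with test curve $Z$. Choose an ample $H$ on $S'$ such that $-K_V+\pi^*H$ is ample, and let $M$ be the pullback of the latter to $W$. Then $K_W+M$ is the pullback of $H$ plus an effective divisor exceptional over $V$. Thus $\deg M\geqslant1$ and $(K_W+M)\cdot Z=0$. Proposition~\ref{NF} and \eqref{EqTest} give $\KK\subset\CC(S')$. If the inclusion were strict, $X_\eta$ would be a surface birational to a conic bundle, contrary to its rigidity.

(ii) Run the MMP over $T$ on a smooth model and apply (i).

(iii) Take $Y\to T$ and $H$ as in Definition~\ref{DefCY}. A test curve $Z$ satisfies $K_W\cdot Z=K_Y\cdot Z\leqslant0$. Suppose that $\CC(T)\not\subset\KK$. Then the pullback $M$ of a sufficiently ample divisor on $T$ has $\deg M\geqslant1$ and $M\cdot Z=0$. We conclude by Proposition~\ref{NF} and \eqref{EqTest}.

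It remains to exclude the case $\CC(T)\subsetneq\KK$. For each $\varepsilon$ there is a $\QQ$-divisor $\Delta_\varepsilon\geqslant0$ with $K_Y+\Delta_\varepsilon\sim_{\QQ,T}\varepsilon H$. Let $p:Y'\to Y$ be a minimal model over $Y$ of a resolution. The divisor $p^*(K_Y+\Delta_\varepsilon)-K_{Y'}$ is effective by the negativity lemma \cite[Lemma~3.39]{KM}. The general fiber of $Y'\to T$ is uniruled, so by (i) the MMP over $T$ ends with a Mori model $\pi:V\to S'$. Let $H_V$ be the pushforward of $p^*H$. Then $-K_V+\varepsilon H_V$ is $\QQ$-effective up to a pullback from $T$, for every $\varepsilon>0$.

Now let $Z$ be a test curve for $S'\to T$. Big divisors have positive degree on $Z$. By Condition~\ref{CondMain}(ii), all horizontal prime divisors, with at most one exception, satisfy
\[
G_\Phi\cdot Z\geqslant(K_{S'}+\Theta')\cdot Z>0.
\]
The exception has $G_\Phi\cdot Z>0$ by Condition~\ref{CondMain}(i). Hence $c=\inf_\Phi G_\Phi\cdot Z$ is positive. The linear function
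\[
\psi(-mK_V+\pi^*G)=G\cdot Z-cm
\]
on $N^1(V)$ is non-negative on prime divisors and vanishes on pullbacks from $T$. Therefore $-c+\varepsilon\psi(H_V)\geqslant0$ for all $\varepsilon>0$, which is absurd.
\end{proof}

\section{Example in relative dimension 1}\label{SecConic}

Here we prove Theorem~\ref{TechTh} in case (i). Let $S$ be smooth of dimension $d\geqslant2$, and let $A$ be an ample divisor with $K_S+\frac13A$ ample. Take linearly independent $\gamma,\varphi\in H^0(S,A)$, and put
\[
s=\gamma/\varphi,\qquad D_c=\{\gamma=c\varphi\}.
\]
Let $a,b\in\KK^*$ and $t\in\CC$.

\begin{Cond}\label{CondConic}
With this notation:
\begin{enumerate}[(i)]
\item $t$ is transcendental over a countable algebraically closed field $k_0$ over which $S,A,\gamma,\varphi,a,b$ are defined;
\item $D_0$ and $D_t$ are smooth and irreducible, $a$ and $b$ are units at their generic points, and none of $a,b,ab$ is a square in $\CC(D_0)$ or in $\CC(D_t)$.
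\end{enumerate}
\end{Cond}

\begin{Remark}\label{RemBertini}
Suppose that none of $a,b,ab$ is a square in $\KK$ and that $A$ is very ample. By Bertini's theorem, a general member of $|A|$ has irreducible preimage in the normalization of $S$ in $\KK(\sqrt a,\sqrt b)$. So Condition~\ref{CondConic} holds for general $\gamma,\varphi$ and very general $t$.
\end{Remark}

Assume Condition~\ref{CondConic}, and let $X_\eta$ be the conic of Theorem~\ref{TechTh}(i). Its equation can be written as
\begin{equation}\label{EqConic}
sx^2-(s-t)y^2+ez^2=0,\qquad e=b(s-t)-as.
\end{equation}
It is smooth because $e|_{D_0}=-bt\neq0$.

\begin{Lemma}\label{LemRes}
Let $\LL/\KK$ be a field extension with $X_\eta(\LL)\neq\emptyset$. Let $v$ be a discrete valuation of $\LL$ extending $\ord_{D_0}$ with ramification index $1$. Then $b$ is a square in the residue field of $v$. The same holds with $D_t$ and $a$ in place of $D_0$ and $b$.
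\end{Lemma}

\begin{proof}
Take a point of $X_\eta$ with $\min\{v(x),v(y),v(z)\}=0$. The equation gives $v(y^2-bz^2)>0$. If $b$ is not a square in the residue field, then $v(y),v(z)>0$. Thus $v(sx^2)\geqslant2$ and $v(x)>0$, a contradiction. The second case is symmetric.
\end{proof}

The next lemma carries positivity from a special fiber to the generic one. The idea of following an MMP on the special fiber is borrowed from proofs of the invariance of plurigenera; see \cite{dFH}.

\begin{Lemma}\label{LemLift}
Let $B$ be a smooth curve and $o\in B$. Let $\mathcal R\subset S\times B$ be a reduced divisor whose components dominate $B$, and suppose that $\mathcal R\supset D_0\times\{o\}$. Let $S'\to S_{\CC(B)}$ be a birational morphism with $S'$ smooth, and let $R'$ be the proper transform of $\mathcal R$. Then $K_{S'}+\frac12R'$ is big.
\end{Lemma}

\begin{proof}
Identify $S$ with $S\times\{o\}$. Let $\mu\geqslant1$ be the coefficient of $D_0$ in $\mathcal R|_S$, and put $\Delta=\frac1{2\mu}\mathcal R$. The open set $U^\circ\subset S\times B$ where $\mult\Delta<1$ contains the generic point of $D_0$.

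Passing to a higher model, we may assume that $S'$ is the generic fiber of a log resolution $\mathcal W$ of $(S\times B,\Delta)$. We write $\Delta$ for all proper transforms of $\Delta$. Let $\mathcal W_1$ be the result of the $(K_{\mathcal W}+\Delta)$-MMP over $S\times B$. The pair $(U^\circ,\Delta)$ is terminal, so $\mathcal W_1\to S\times B$ is small over $U^\circ$ by the negativity lemma. Since $U^\circ$ is smooth, this morphism is an isomorphism over $U^\circ$.

Fix an ample $H_0$ on $\mathcal W_1$ and a rational $\varepsilon>0$. Choose a general effective $H\sim_\QQ\varepsilon H_0$, so that $(\mathcal W_1,\Delta+H)$ is klt. There is an open set $U\subset S\cap U^\circ$, meeting $D_0$, on which $\Delta+H$ restricts to $\frac12D_0$. Run the $(K_{\mathcal W_1}+\Delta+H)$-MMP over $B$ with scaling. We claim that every step is an isomorphism near $U$.

Suppose this holds up to a model $\mathcal V$. Put $N=K_{\mathcal V}+\Delta+H$, and let $S_1$ be the normalization of the closure of $U$ in $\mathcal V$. The fiber $\mathcal V_o$ coincides with $U$ near $U$, and its class restricts trivially to $S_1$. Adjunction for $N+\mathcal V_o$ gives
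\[
N|_{S_1}\sim_\QQ K_{S_1}+\Delta_1,\qquad\Delta_1\geqslant0,\qquad\Delta_1|_U=\tfrac12D_0,
\]
because the different is effective \cite[Proposition~4.5]{Ko13}. By Remark~\ref{RemCan}, for divisible $m$ we have an inclusion
\begin{equation}\label{EqIncl}
H^0\big(S,m(K_S+\tfrac12D_0)\big)\subset H^0\big(S_1,m(K_{S_1}+\Delta_1)\big),
\end{equation}
and the two line bundles agree on $U$. As $K_S+\frac12D_0$ is ample, these sections have no base points on $U$ and embed $U$. So $N$ has positive degree on every curve in $\mathcal V_o$ which meets $U$. The exceptional locus of the next extremal contraction is therefore disjoint from $U$. This proves the claim.

In particular, the MMP ends with a model $\mathcal V$ on which $N$ is nef over $B$. By \eqref{EqIncl}, the volume of $N$ on the generic fiber is
\[
N^d\cdot\mathcal V_o\geqslant(N|_{S_1})^d\geqslant(K_S+\tfrac12D_0)^d>0.
\]
The MMP preserves this volume, and the bound does not depend on $\varepsilon$. Letting $\varepsilon\to0$, we see that $K_{\mathcal W_1}+\Delta$ is big on the generic fiber. Hence so is $K_{\mathcal W}+\Delta$, and it remains to note that $\frac1{2\mu}\leqslant\frac12$.
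\end{proof}

\begin{Lemma}\label{LemDouble}
Let $r\in\KK^*$ be such that $X_\eta$ has a point over $\KK(\sqrt r)$. Let $S'$ be any birational model of $S$, and let $R$ be the sum of the prime divisors of $S'$ along which $r$ has odd order. Then $K_{S'}+\frac12R$ is big.
\end{Lemma}

\begin{proof}
Bigness is preserved by birational pushforward, so we may assume that $S'$ is smooth and dominates $S$.

Suppose that $r$ has even order along $D_0$. Multiplying by a square, make it a unit there. By Lemma~\ref{LemRes}, $b$ becomes a square in $\CC(D_0)(\sqrt r)$, so $rb$ is a square in $\CC(D_0)$. In the same sense, $ra$ is a square in $\CC(D_t)$ if $r$ has even order along $D_t$.

We now let $t$ tend to $0$. Let $\tau$ be a variable. By Condition~\ref{CondConic}(i), there is a $k_0$-isomorphism $\CC\cong\overline{\CC(\tau)}$ sending $t$ to $\tau$. So we may work over $\overline{\CC(\tau)}$, with $t=\tau$ and with $S,s,a,b$ defined over $\CC$. Choose a finite cover $B$ of the $\tau$-line such that $r$, $S'\to S$ and the square roots just found are defined over $\CC(B)$. Fix $o\in B$ over $\tau=0$. After a further cover, $r$ has even order along $S\times\{o\}$. Let $\mathcal R$ be the sum of the prime divisors of $S\times B$ along which $r$ has odd order. By Lemma~\ref{LemLift}, it is enough to show that $\mathcal R\supset D_0\times\{o\}$.

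Assume the contrary. Let $\mathcal O$ be the local ring of $S\times B$ at the generic point of $D_0\times\{o\}$. It is factorial, so after multiplying by a square we have $r\in\mathcal O^*$. The rings $\mathcal O/(s)$ and $\mathcal O/(s-\tau)$ are discrete valuation rings with the same residue field $\CC(D_0)$. The unit $rb$ is a square in the first, and $ra$ is a square in the second. Thus $ab$ is a square in $\CC(D_0)$, contrary to Condition~\ref{CondConic}(ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TechTh} in case (i)]
By Proposition~\ref{PropUnique}, it is enough to check Condition~\ref{CondMain} for $\Theta=\frac16(D_0+D_t)$.

Let $\pi:V\to S'$ be a Mori model. To prove $\QQ$-linear equivalences on $S'$ we may discard subsets of codimension $2$. Since $V$ is smooth in codimension $2$, we may then treat $\pi$ as a flat family of plane conics with $V$ and $S'$ smooth. Its discriminant divisor $D$ satisfies the standard formula $\pi_*(K_{V/S'}^2)\sim-D$; see \cite{Sa,Pr}.

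We have $D\geqslant6\Theta'$. Indeed, suppose that $D_0$ appears on $S'$ and that $\pi$ is smooth over its generic point. Apply Lemma~\ref{LemRes} to $\LL=\CC(V)$ and the divisor lying over $D_0$. Then $b$ is a square in the function field of a smooth conic over $\CC(D_0)$, hence in $\CC(D_0)$, a contradiction. The same argument applies to $D_t$.

Lemma~\ref{LemRes} also shows that $X_\eta(\KK)=\emptyset$. Hence every horizontal prime divisor $\Phi$ has even degree $2m$ over $S'$, and
\[
\Phi\sim_\QQ m(-K_{V/S'}+\pi^*P),\qquad P=G_\Phi-K_{S'}.
\]
For a second such divisor $\Phi'\neq\Phi$, the divisor
\[
\pi_*(\Phi\cdot\Phi')\sim_\QQ mm'(2P+2P'-D)
\]
is effective. So $\frac12(P+P')-\frac14D$ is $\QQ$-effective, which gives Condition~\ref{CondMain}(ii).

Differentiating the equation of $\Phi$ along the fibers gives a non-zero section of $\omega_{V/S'}(\Phi)|_\Phi$. It vanishes wherever $\Phi\to S'$ is not \'etale. The pushforward of its divisor of zeros is an effective divisor
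\[
J\sim_\QQ\pi_*\big(\Phi\cdot(\Phi+K_{V/S'})\big)\sim_\QQ2m(2m-1)P-m(m-1)D.
\]
If $m\geqslant2$, then $\frac{m-1}{2(2m-1)}\geqslant\frac16$. So $P-\Theta'$ is $\QQ$-effective, and $G_\Phi$ is big by Remark~\ref{RemCan}. If $m=1$, then $\CC(\Phi)=\KK(\sqrt r)$ for some $r$, and $J\geqslant R$ in the notation of Lemma~\ref{LemDouble}. So $G_\Phi\sim_\QQ K_{S'}+\frac12J$ is big in this case too.
\end{proof}

\section{Example in relative dimension 2}\label{SecDP}

Here we prove Theorem~\ref{TechTh} in case (ii). Let $S$ be smooth of dimension at least $1$, and let $A$ be an ample divisor with $K_S+\frac16A$ ample. Take non-zero $\gamma,\varphi\in H^0(S,A)$ and put $s=\gamma/\varphi$.

\begin{Cond}\label{CondDP}
The divisor $\Gamma=\{\gamma=0\}$ is smooth, and $\varphi$ does not vanish identically on any component of $\Gamma$.
\end{Cond}

This holds if $A$ is very ample and $\gamma,\varphi$ are general. Consider the smooth del Pezzo surface of degree $1$
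\[
F=\{w^2=z^3+x^4z+y^6\}\subset\PP(1,1,2,3).
\]
Let $\zeta$ be a primitive sixth root of unity, and let $g$ be the automorphism
\[
(x:y:z:w)\mapsto(x:\zeta^2y:z:-w).
\]
Let $g$ act on $\widetilde\KK=\KK(s^{1/6})$ by $s^{1/6}\mapsto\zeta s^{1/6}$. The quotient of $F_{\widetilde\KK}$ by the diagonal action is the surface $X_\eta$ of Theorem~\ref{TechTh}(ii). The Bertini involution $g^3$ acts as $-1$ on $K_F^\perp\subset\operatorname{Pic}F$, so $\operatorname{Pic}X_\eta=\ZZ K_{X_\eta}$.

The fixed locus of $g^3$ is $\{w=0\}\cup\{x=y=0\}$, and that of $g^2$ is $\{y=0\}\cup\{x=z=0\}$. Hence $g$ has finitely many fixed points, and they lie on the smooth curve $\{y=0\}$.

Part (i) of the next lemma is well known; see \cite{Pa,Kr}.

\begin{Lemma}\label{LemLC}
Let $\Delta\sim_\QQ-K_F$ be an effective $\QQ$-divisor defined over an algebraically closed field containing $\CC$.
\begin{enumerate}[(i)]
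\item The pair $(F,\Delta)$ is log canonical.
\item If $P$ is fixed by $g$, there is a curve $H\ni P$ defined over $\CC$ such that $(F,\Delta+H)$ is log canonical at $P$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Given a point $P$, take $C\in|-K_F|$ through $P$. The curve $C$ is irreducible. It is smooth or nodal, because $x^4$ and $y^6$ have no common zero on $\PP^1$. Write $\Delta=\theta C+\Delta'$, where $C$ is not a component of $\Delta'$. Then $\mult_P\Delta'\leqslant\Delta'\cdot C=1-\theta$. So $\Delta$ is a convex combination of two divisors which are log canonical at $P$, and (i) follows.

In (ii) we can take $C=\{y=0\}$, which gives $\mult_P\Delta\leqslant1$. A curve $H$ which is smooth at $P$ with a general tangent direction has $(\Delta\cdot H)_P\leqslant1$. Now apply inversion of adjunction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TechTh} in case (ii)]
Put $\Theta=\frac16\Gamma$. Let $\Phi$ be a horizontal prime divisor on a Mori model $\pi:V\to S'$. We show that $G_\Phi-(K_{S'}+\Theta')$ is $\QQ$-effective. This implies both parts of Condition~\ref{CondMain}, and Proposition~\ref{PropUnique} then applies.

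Let $\sigma\in H^0(X_\eta,-mK_{X_\eta})$ be an equation of $\Phi$, and let $\omega$ be a non-zero rational top form on $S$. Then $\Omega=\sigma^{-1}\otimes\omega^{\otimes m}$ is a rational $m$-canonical form on $X$. Its divisor on $V$ is $-\Phi+m\pi^*G$, where $G$ is a $\QQ$-divisor in the class $G_\Phi$.

Write $\sigma=\sum c_j\sigma_j$, where the $\sigma_j$ form a basis of $g$-eigenvectors of $H^0(F,-mK_F)$ and $c_j\in\widetilde\KK$. Since $\sigma$ is invariant, $c_j^6\in\KK$. Fix $j$ with $c_j\neq0$, and define on $S'$
\[
N=\dv(\omega)-\tfrac1{6m}\dv(c_j^6)\sim_\QQ K_{S'}.
\]
We prove that $G\geqslant N+\Theta'$ by comparing the coefficients $G_Q$ and $N_Q$ along each prime divisor $Q\subset S'$. Write $\pi^*Q=\mu E$ with $E$ prime and $\mu$ a positive integer.

Let $\widetilde S$ be the normalization of $S'$ in $\widetilde\KK$. Choose a divisorial valuation $\widetilde E$ of $\CC(F\times\widetilde S)$ over $E$, with ramification index $e$. It lies over a prime divisor $\widetilde Q\subset\widetilde S$, with ramification index $e_0$ over $Q$. Put $F_0=F\times\widetilde Q$, so that $\ord_{\widetilde E}F_0=e\mu/e_0$.

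For a divisorial valuation $v$ put $\lambda(v)=1+\frac1m\ord_v\Omega$. The Hurwitz formula gives
\begin{align*}
\lambda(\widetilde E)&=e\lambda(E)=e(1+\mu G_Q),\\
\lambda(F_0)&=e_0(1+\ord_Q\omega)-\tfrac1m\min_i\ord_{\widetilde Q}c_i\geqslant e_0(1+N_Q).
\end{align*}
Over a neighborhood of the generic point of $\widetilde Q$, the divisor $-\frac1m\dv\Omega$ on $F\times\widetilde S$ equals $\Delta+(1-\lambda(F_0))F_0$. Here $\Delta$ is effective, does not contain $F_0$, and has class $-K_F$ on the fibers. Let $\alpha$ be the log discrepancy of $\widetilde E$ with respect to $(F\times\widetilde S,\Delta+F_0)$. Then $\lambda(\widetilde E)=\alpha+\lambda(F_0)\ord_{\widetilde E}F_0$. Combining these formulas, we get
\begin{equation}\label{EqCoef}
G_Q-N_Q\geqslant1-\frac1\mu+\frac{\alpha}{e\mu}.
\end{equation}
Lemma~\ref{LemLC}(i) and inversion of adjunction \cite[Theorem~5.50]{KM} give $\alpha\geqslant0$. Hence $G_Q\geqslant N_Q$.

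Suppose that $Q$ is a component of $\Theta'$. If $\mu\geqslant2$, then \eqref{EqCoef} gives $G_Q-N_Q\geqslant\frac12$. If $\mu=1$, then $\ord_Es=1$. Thus $e=6$, and $g$ fixes $\widetilde E$ and acts trivially on its residue field. The center of $\widetilde E$ is therefore $\{P\}\times\widetilde Q$ for a fixed point $P$ of $g$. By Lemma~\ref{LemLC}(ii) and inversion of adjunction, the pair stays log canonical at the generic point of this center after adding $H\times\widetilde S$. So $\alpha\geqslant1$, and \eqref{EqCoef} gives $G_Q-N_Q\geqslant\frac16$.
\end{proof}

\section{Rationally connected varieties of maximal length}

We first show that the conic bundles of Section~\ref{SecConic} become simple after multiplication by a projective space. Then we prove Theorem~\ref{MainTh}.

\begin{Lemma}\label{LemFT}
Let a finite group $\Sigma$ act faithfully on a variety $Y$ of Fano type, and put $\LL=\CC(Y)^\Sigma$. Let $c,q\in\LL^*$, where $c$ is a square in $\CC(Y)$. Then there is a $\Sigma$-equivariant surjection $Y'\to Y$ such that $Y'$ is of Fano type and $\CC(Y')^\Sigma$ is the function field of the conic $x^2-cy^2=qz^2$ over $\LL$.
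\end{Lemma}

\begin{proof}
Choose an invariant effective Cartier divisor $E$ such that $q$ is a section of $\mathcal O_Y(2E)$, and let $Q$ be the divisor of this section. Consider the split $\PP^2$-bundle over $Y$ with coordinates $x,y,z$ of classes $\xi+E,\xi+E,\xi$. Let $p:Y'\to Y$ be the hypersurface $x^2-y^2=qz^2$ in it. It is normal, and $K_{Y'/Y}=-\xi$. Let $\Sigma$ fix $x$ and $z$, and let it act on $y$ by the same character as on $\sqrt c$. Then $\CC(Y')^\Sigma$ is as required.

Let $(Y,\Delta)$ be any klt pair. We claim that $(Y',p^*\Delta)$ is log canonical. Near the points where $p$ is not smooth, $Y'$ is the divisor $\{uv=q\}$ in $Y\times\mathbb A^2$. Rescaling $u$ degenerates it to $\{uv=0\}$, and the pair $(Y\times\mathbb A^2,\Delta\times\mathbb A^2+\{uv=0\})$ is log canonical. The claim follows from the openness of log canonicity in families and adjunction. Applying it to $\Delta+\varepsilon Q$, we see that $(Y',p^*\Delta)$ has no log canonical center over $Q$. Away from $Q$ the map $p$ is smooth, so $(Y',p^*\Delta)$ is klt.

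Now choose $\Delta$ with $-(K_Y+\Delta)$ ample. The divisor $Z=\{z=0\}$ consists of two disjoint sections in the smooth locus of $p$. So for small $\delta>0$ the pair $(Y',p^*\Delta+(1-\delta)Z)$ is klt. Its anti-log-canonical class $-p^*(K_Y+\Delta)+\delta\xi$ is ample.
\end{proof}

The next lemma is an instance of the familiar comparison of two varieties through a torsor under a rational torus.

\begin{Lemma}\label{LemTorus}
Let $X_\eta$ be the conic \eqref{EqConic}, and let $U$ be the $\KK$-variety
\[
x_1^2-ay_1^2=(s-t)w,\qquad x_2^2-by_2^2=sw,\qquad x_3^2-aby_3^2=bew,\qquad w\neq0.
\]
Then $X_\eta\times\PP^4$ is birational to $U\times\PP^1$ over $\KK$.
\end{Lemma}

\begin{proof}
The variety $U$ is a torsor under the four-dimensional torus $\mathbb T$ of triples of elements of $\KK(\sqrt a)$, $\KK(\sqrt b)$, $\KK(\sqrt{ab})$ with equal non-zero norms. Put $\KK'=\KK(\sqrt a,\sqrt b)$. The norms from $\KK'$ to its three quadratic subfields give a homomorphism of three-dimensional tori
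\[
(R_{\KK'/\KK}\mathbb G_m)/\mathbb G_m\to\mathbb T/\mathbb G_m.
\]
Geometrically it is $(\xi_1:\dots:\xi_4)\mapsto(\xi_i\xi_j)_{i<j}$, so it is injective and hence an isomorphism. Thus $\mathbb T/\mathbb G_m$ is rational, and so is $\mathbb T$ by Hilbert's Theorem~90.

The torsor $U$ has a point over $\KK(X_\eta)$. In the chart $z=1$ it is given by the triple $(x+\sqrt a,\ y+\sqrt b,\ bx+y\sqrt{ab})$, with $w=(y^2-b)/s$. So $X_\eta\times U$ is birational to $X_\eta\times\PP^4$.

As $-1$ is a square, the Brauer class of $X_\eta$ is the symbol $(se,(s-t)e)$. The equality $b(s-t)-as=e$ gives $(ase,b(s-t)e)=0$. Expanding this, we find
\[
(se,(s-t)e)=(a,s-t)+(b,s)+(ab,be).
\]
Over $\KK(U)$ the right-hand side equals $(a,w)+(b,w)+(ab,w)=0$. So $X_\eta\times U$ is also birational to $\PP^1\times U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{MainTh}]
\emph{The upper bounds.} Run the MMP on a resolution of $X$, then on a resolution of the base of the resulting Mori fiber space, and so on. This gives a tower of fibrations of Fano type. If it has $n$ steps, then $X_2$ is a rational surface, and the last two steps can be replaced by $\PP^2\to\operatorname{Spec}\CC$. Hence $\ell(X)\leqslant n-1$.

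The composition of two consecutive steps of relative dimension $1$ has rational geometric generic fiber. So there is a tower of fibrations weakly of Fano type in which no two consecutive steps have relative dimension $1$. If it has $k$ steps, then $n\geqslant k+\lfloor k/2\rfloor$, that is, $3k\leqslant2n+1$.

\smallskip
\emph{Part (i).} Let $X_1=\PP^{n-k+1}$, and let $a,b$ be two of its affine coordinates. For $2\leqslant i\leqslant k$, construct a smooth $X_i\to X_{i-1}$ as in Section~\ref{SecConic}, always with the same $a$ and $b$. Remark~\ref{RemBertini} applies because $\CC(X_1)$ is algebraically closed in $\CC(X_{i-1})$. Theorem~\ref{TechTh} gives $\ell(X_i)=\ell(X_{i-1})+1$, so $X=X_k$ has length $k$. Each conic contains the point $(\sqrt a:\sqrt b:1)$. Hence $\CC(X)(\sqrt a,\sqrt b)$ is purely transcendental over $\CC$, and $X$ is unirational.

Let $\Sigma=(\ZZ/2)^2$ act by changing the signs of $\sqrt a$ and $\sqrt b$. We construct $\Sigma$-varieties $Y_i$ of Fano type with $\sqrt a,\sqrt b\in\CC(Y_i)$ and
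\[
\CC(Y_i)^\Sigma\cong\CC(X_i\times\PP^{4i-4})\quad\text{over }\CC(X_1).
\]
Let $Y_1$ be the projective space with function field $\CC(X_1)(\sqrt a,\sqrt b)$. Given $Y_{i-1}$, multiply it by $\PP^1$ with invariant coordinate $w$. Apply Lemma~\ref{LemFT} to each of the three equations of $U$ in turn, and multiply by $\PP^1$ once more. By Lemma~\ref{LemTorus}, the result can be taken as $Y_i$. The image of a variety of Fano type under a surjective morphism is of Fano type \cite[Corollary~5.2]{FG}. So $Y_k/\Sigma$ is of Fano type, and it is birational to $X\times\PP^{4k-4}$.

\smallskip
\emph{Part (ii).} Write $n=3q+r$ with $0\leqslant r\leqslant2$. Let $(d_1,\dots,d_k)$ consist of $q$ copies of $(1,2)$, followed by $r$ if $r\neq0$. Then $\sum d_i=n$ and $k=\lfloor(2n+1)/3\rfloor$. Start with $X_0=\operatorname{Spec}\CC$ and $X_1=\PP^1$. For $i\geqslant2$, construct a morphism of smooth varieties $X_i\to X_{i-1}$ as in Section~\ref{SecConic} if $d_i=1$, and as in Section~\ref{SecDP} if $d_i=2$. All $X_i$ are rationally connected by \cite[Corollary~1.3]{GHS}.

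We choose the data for this step as follows. For $0\leqslant j\leqslant i-2$, let $S_j$ be the geometric generic fiber of $X_{i-1}\to X_j$. It is smooth of positive dimension. If $d_i=1$, then $\dim S_j\geqslant d_{i-1}=2$. In that case let $a$ and $b$ be ratios of general sections of a very ample line bundle, so that none of $a,b,ab$ is a square on any $S_j$. Take $A$ sufficiently ample, $\gamma,\varphi$ general, and $t$ very general.

Then Condition~\ref{CondConic} or~\ref{CondDP} holds on every $S_j$. Indeed, $K_{S_j}$ is the restriction of $K_{X_{i-1}}$, so the ampleness requirements are inherited. Bertini's theorem applies because complex points of $|A|$ remain Zariski dense after extension of the ground field. Finally, let $k_0$ be a countable algebraically closed field of definition of the tower up to $X_{i-1}$ and of $A,a,b,\gamma,\varphi$. The data on $S_j$ are defined over $\overline{k_0(X_j)}$, and $t$ is transcendental over this field.

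By Theorem~\ref{TechTh} over $S_j$, the geometric generic fiber of $X_i\to X_j$ is not birational to a variety of Fano type for $j\leqslant i-2$.

On the other hand, every fibration $X_i\dashrightarrow T$ with rationally connected general fiber is one of the maps $X_i\to X_j$. This is clear for $i=1$. For $i\geqslant2$, Theorem~\ref{TechTh} gives $\CC(T)\subset\CC(X_{i-1})$. If the inclusion is strict, then $X_{i-1}\dashrightarrow T$ has rationally connected general fiber, and we use induction.

Thus $X_i\to X_{i-1}$ is the only fibration of $X_i$ weakly of Fano type. It follows that $\bar\ell(X_k)=k$.
\end{proof}

\begin{Example}
Let $t$ be a transcendental number and put $s=1+a^{10}+b^{10}$. Condition~\ref{CondConic} holds on $\PP^2$ with affine coordinates $a,b$. So the threefold
\[
\{s(x^2-a)=(s-t)(y^2-b)\}\subset\mathbb A^4_{a,b,x,y}
\]
is not birational to a variety of Fano type, while its product with $\PP^4$ is.
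\end{Example}

\begin{Remark}
We do not know whether there is a rationally connected variety which is not stably birational to any variety of Fano type. Theorem~\ref{MainTh}(i) shows that neither maximal length nor uniqueness of the tower is an obstruction to such a stable equivalence.
\end{Remark}

\end{document}
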